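\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\G{{\mathsf G}}
\def\one{{\mathbf 1}}
\def\Id{{\mathrm{Id}}}
\def\Fr{{\mathrm F}}
\def\Bin{{\mathrm{Bin}}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Finding planted cliques of size $\sqrt n$ in adversarial host graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a model proposed by Feige, an adversary fixes a host graph on $n$ vertices, and a clique is then planted on $k$ uniformly random vertices. When the host is an Erd\H{o}s--R\'enyi graph, the clique can be found in polynomial time once $k$ is of order $\sqrt n$. For general hosts of maximum degree at most $(1-p)n$, with $p>0$ fixed, the known polynomial-time algorithms need $k=n^{1-o(1)}$. We show that $k\ge C(p)\sqrt n$ suffices for every such host: a polynomial-time algorithm outputs a list of $k$-cliques which contains the planted one with probability $1-e^{-\Omega(k^2/n)}$. Under the planted clique conjecture, the order $\sqrt n$ is optimal. If only the edge density of the host is bounded away from one, we still find a clique of size $\Omega(k)$. The algorithm resembles that of Gheissari, Jagannath, and Xu in descending from the largest configuration, but it begins by discarding directions rather than vertices. To prove that the clique survives the descent, we hide it among further cliques planted by the algorithm itself.
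\end{abstract}

\maketitle

\section{Introduction}

An algorithm for a planted problem can draw on two sources of randomness: that of the hidden object, and that of the background in which it is hidden. Most analyses lean heavily on the second, through the concentration of degrees or of the spectrum. One would like to know whether this is necessary, or whether an object placed at random can be found in any background at all.

The planted clique problem~\cite{Jer92,Kuc95} is the natural place to ask. In the worst case it is NP-hard to approximate the largest clique within a factor $n^{1-\varepsilon}$~\cite{Zuc07}. A clique of size $k\ge C\sqrt n$ planted in $\G(n,\frac12)$, on the other hand, can be recovered by spectral methods~\cite{AKS98}, by semidefinite programming~\cite{FK00}, or by removing vertices of low degree~\cite{FR10}. The planted clique conjecture asserts that no polynomial-time algorithm succeeds when $k=o(\sqrt n)$, and it is supported by sum-of-squares lower bounds~\cite{BHK19}.

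To separate the two kinds of randomness, Feige~\cite{Fei21} proposed planting a clique at random in an \emph{arbitrary} host graph, and asked what can then be achieved efficiently. The analogous model for coloring was studied by David and Feige~\cite{DF16}, with expanders as hosts. The first positive answer for cliques is due to Agrimonti, Bressan, and d'Orsi~\cite{ABD25}. For hosts of maximum degree at most $(1-p)n$ and $k=cn$, they find a clique of size $(c/3)^{O(c^{-1}\log(2/p))}n$ in nearly linear time. For fixed $p$, this is a power of $n$ only when $c=\Omega(\log\log n/\log n)$. One can go a little further by guessing $O(\log(n/k))$ vertices of the clique, which takes polynomial time for $k\ge ne^{-O(\sqrt{\log n})}$. To our knowledge, no polynomial-time algorithm was known for $k\le n^{1-\varepsilon}$, for any fixed $\varepsilon>0$.

The scale $\sqrt n$ has been reached, exactly or up to a logarithm, in several models that keep part of the background random. Feige and Grinberg~\cite{FG20} let an adversary place the clique in a random host. In the model of Feige and Kilian~\cite{FK01}, the edges leaving the clique are drawn independently. There $k\ge n^{1/2+\varepsilon}$ suffices~\cite{BKS23}, and so does $k\ge C\sqrt{n\log n}$ if the adversary may not delete those edges~\cite{BBKS24,GW25}. G\"obel, Ruff, and Schiller~\cite{GRS25} recover the cliques of dense random intersection graphs for $k\gg\sqrt{n\log n}$. These results do not apply to Feige's model, in which the edges leaving the clique can be as structured as the host.

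Also related is the work of Gheissari, Jagannath, and Xu~\cite{GJX23} on the Erd\H{o}s--R\'enyi host. They replace the clique constraint by a penalty on missing edges, and show that gradient descent succeeds if it starts from the full vertex set. From that start the descent coincides for a long time with the peeling process of~\cite{FR10}. It cannot get stuck while many wrong vertices remain, most of the clique survives it, and it ends in the basin of attraction of the clique. In an arbitrary host this process has no reason to work, since planting changes a degree by at most $k$ while the degrees of the host may vary by order $n$.

We give an algorithm that succeeds in every host: it first peels \emph{directions} off the matrix of missing edges, and uses this vertex peeling as its last step. This settles the problem for hosts whose degrees are bounded away from $n$: the clique can be recovered as soon as $k\ge C\sqrt n$. In terms of the order of the clique size, no such host is harder than the Erd\H{o}s--R\'enyi graph is believed to be.

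\subsection{Main results}
Let $H$ be a graph on $V=[n]$. We write $G\sim\G(H,k)$ if $G$ is obtained by choosing $S\subseteq V$ uniformly among the sets of size $k$ and adding to $H$ all edges inside $S$. The algorithm is given $G$ and $k$, but not $H$. The host may itself have been built by planting $k$-cliques at random, so in general one can only ask for a list containing $S$.

\begin{Th}\label{thm:main}
For every $p\in(0,1)$ there are constants $C(p)$, $n_0(p)$ and a randomized polynomial-time algorithm with the following property. Let $n\ge n_0$, let $H$ be any graph on $n$ vertices with maximum degree at most $(1-p)n$, and let $C\sqrt n\le k\le n$. On input $G\sim\G(H,k)$, with probability at least
\[
1-\exp\Big(-\frac{k^2}{C^2n}\Big)\,,
\]
the algorithm outputs a list of $k$-cliques of $G$ that contains $S$. If $H$ has no clique of size greater than $pk/2$, then with the same probability the list consists of $S$ alone.
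\end{Th}

\begin{Rem}
For $p\le\frac13$, a typical sample from $\G(n,\frac12)$ is an allowed host, so the order $\sqrt n$ cannot be improved unless the planted clique conjecture is false. The failure probability is below any given $\varepsilon$ once $k/\sqrt n$ is a large enough constant, and it tends to zero when $k/\sqrt n\to\infty$. The exponent of the running time depends on $p$, and the algorithm is much slower than that of~\cite{ABD25}. We make no attempt to optimize constants.
\end{Rem}

The algorithm works as follows. Let $B$ be the matrix of missing edges. The common neighborhood $N(T)$ of a few vertices $T\subseteq S$ contains $S$, but it also contains linearly many other vertices, and on these $B$ may have many singular values of order $k$ which mask the clique. We therefore start from the whole space and run a descent on the squared Frobenius norm. We draw random tuples $T$, and whenever some unit vector supported on $N(T)$ has an image of length more than $\alpha k$, where $\alpha$ is a small constant, we project that vector out. There can be only $O(n^2/k^2)$ such moves. When $k\ge C\sqrt n$ this is far fewer than the number of disjoint tuples, so eventually a fresh tuple is unlikely to trigger a move.

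Now take $T\subseteq S$. By a coupling with the graph in which $S$ was not planted, the set $N(T)\setminus S$ lies in the neighborhood of just such a fresh tuple. What is left of the matrix on $N(T)$ is then essentially due to $S$. Two further peeling processes extract it.

\subsubsection{The role of the additional cliques}
The difficulty is to show that the descent does not project out $S$ as well. The directions it removes depend on $S$, and the comparison of degrees with binomial processes used in~\cite{FR10,GJX23} has no analogue here. Instead, the algorithm begins by planting order $n^2/k^2$ random cliques of its own, which are exchangeable with $S$. A vector supported on the neighborhood of a random tuple has small total overlap with all of these cliques. Hence the whole descent does little damage to the average clique, and by symmetry it does little damage to $S$.

Several of the ingredients have precedents. Planting additional cliques in order to use symmetry goes back at least to the hardness reductions of Dughmi~\cite{Dug14}; see also~\cite{BCKS16}. Restricting to a common neighborhood appears in~\cite{AKS98}, and the Frobenius potential is that of Frieze and Kannan~\cite{FrK99}. The passage from few moves to good behavior on a fresh sample is the online-to-batch argument of learning theory~\cite{Lit89}. The inequality for products of projections in Lemma~\ref{lem:directions} is from~\cite{Gao15}, and the process in Lemma~\ref{lem:weights} is a version of the filter from robust statistics~\cite{DKK19}.

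\subsubsection{Hosts with vertices of high degree}
A vertex which is adjacent to everything in $H$ is not affected by the planting, so without a degree bound one cannot hope to list $S$ exactly. A constant fraction of its size is still attainable, provided that the host is not almost complete.

\begin{Th}\label{thm:density}
For every $p\in(0,1)$ there are a constant $C'(p)$ and a randomized polynomial-time algorithm with the following property. If $H$ has at most $(1-p)\binom n2$ edges and $C'\sqrt n\le k\le n$, then on input $G\sim \G(H,k)$ the algorithm finds a clique of size at least $\sqrt p\,k/2$ with probability at least $1-\exp(-k^2/(C'^2n))-o(1)$.
\end{Th}

We deduce this from Theorem~\ref{thm:main} in Section~\ref{sec:density}. Both theorems treat $p$ as fixed. It would be interesting to determine the threshold when $p$ tends to zero with $n$.

\section{The peeling processes}\label{sec:process}

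In this section we define the algorithm and prove its deterministic properties. A \emph{non-neighbor} of $v$ is a vertex other than $v$ which is not adjacent to it. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_\Fr$ for the Frobenius norm, $\one_A$ for the indicator vector of $A$, and $D_A=\diag(\one_A)$. As usual, singular value decompositions are treated as exact polynomial-time operations. Ties are broken by a fixed rule that depends only on the matrix or graph at hand.

We use the Chernoff bounds for a binomial or hypergeometric variable $\xi$ in the following form: $\P(\xi\le(1-\theta)\mu)\le e^{-\theta^2\mu/2}$ if $\E\xi\ge\mu$ and $0<\theta<1$, and $\P(\xi\ge2\mu)\le e^{-\mu/3}$ if $\E\xi\le\mu$. The only other probabilistic input is the following.

\begin{Lemma}[Bandeira and van Handel]\label{lem:bvh}
There is an absolute constant $c_*\ge1$ such that if $\Xi$ is an $a\times a'$ matrix with independent entries distributed as $\mathrm{Bernoulli}(q)-q$, and $r\ge a+a'$, then
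\[
\P\big(\|\Xi\|^2>c_*qr\big)\le re^{-qr/c_*}\,.
\]
\end{Lemma}

Indeed, let $A$ be a symmetric $d\times d$ matrix whose entries on and above the diagonal are independent, centered, and bounded by $1$, and let $\sigma^2\ge\max_i\sum_j\E A_{ij}^2$. By \cite[Corollary 3.12 and Remark 3.13]{BvH16}, $\P(\|A\|\ge c\sigma+s)\le de^{-s^2/c}$ for an absolute constant $c$ and all $s\ge0$. The lemma is this bound for the symmetric dilation of $\Xi$, with $\sigma=s=\sqrt{qr}$.

\subsection{The algorithm}
Fix $p$, and define constants depending only on $p$ by
\begin{equation}\label{eq:constants}
\begin{gathered}
\delta=\frac p{16}\,,\qquad \alpha=\frac{\delta^{3/2}}8\,,\qquad \Lambda^2=\frac{3200\,c_*}{\alpha^2}\,,\qquad \rho=\frac{\alpha^4}{16000\,c_*\Lambda^2}\,,\\
t=\Big\lceil\frac4p\log\frac{500}\rho\Big\rceil\,,\qquad \lambda=\max\Big\{\frac1\rho,\frac{1000\,t}{\alpha^2}\Big\}\,,\qquad C^2=\frac{128\lambda}p\,.
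\end{gathered}
\end{equation}
Let $q=k/n$. We assume for now that $q\le q_0$, where $q_0(p)>0$ is a sufficiently small constant; the remaining case is easy and is treated in the proof of Theorem~\ref{thm:main}. Set
\[
b=\lceil\lambda/q^2\rceil\,,\qquad\kappa=qb\,,\qquad m=\lfloor1/(8q^2)\rfloor\,,\qquad M=\lfloor b/(5t)\rfloor\,,\qquad L=(\alpha q)^{-2}\,.
\]
Thus $\kappa$ is the expected number of clique vertices in a block of $b$ vertices. For $q_0$ small,
\begin{equation}\label{eq:relations}
\lambda\le q^2b\le2\lambda\,,\qquad \kappa\ge\frac1q\,,\qquad\frac1{16q^2}\le m\le\rho b\,,\qquad L\le\frac{16m}{\alpha^2}\,,\qquad L\le\frac M{100}\,.
\end{equation}

The algorithm performs $J=\lfloor pn/(16b)\rfloor$ \emph{trials}, which together use at most $pn/4$ vertices. Each trial has four steps.

\begin{enumerate}[label=(\arabic*),itemsep=4pt]
\item \emph{Planting.} Draw a uniformly random sequence of $4b$ distinct vertices not used in earlier trials, and cut it into four lists $X,Y,Z,Z'$ of length $b$. Draw independent subsets $S_1,\dots,S_{m-1}$ of these $4b$ vertices, each containing each vertex independently with probability $q$. Let $G^+$ be the graph induced by $G$ on the $4b$ vertices, with every $S_i$ completed to a clique. Let $B\in\{0,1\}^{Y\times X}$ have $B_{yx}=1$ exactly when $xy$ is not an edge of $G^+$. For $T\subseteq Z\cup Z'$, let $N(T)$ be the set of vertices of $X$ adjacent in $G^+$ to all of $T$.

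\item \emph{Peeling directions.} Let $\Pi$ be the orthogonal projection onto the span of the left singular vectors of $B$ with singular value greater than $\Lambda\kappa$, and let $R_0=(\Id-\Pi)B$. Cut the first $5tM$ entries of $Z$ into tuples $T_1,\dots,T_M$ of length $5t$, and cut each $T_\ell$ into five groups $T_{\ell,1},\dots,T_{\ell,5}$ of length $t$. Call round $\ell$ \emph{admissible} if $|N(T_{\ell,g})|\le\rho b$ for all five $g$.

Start with $R=R_0$ and go through the rounds $\ell=1,\dots,M$. In an admissible round, as long as $\|RD_{N(T_\ell)}\|>\alpha\kappa$, take a unit vector $\varphi$ supported on $N(T_\ell)$ that maximizes $\|R\varphi\|$, and make the \emph{move}
\[
R\leftarrow R(\Id-\varphi\varphi^\top)\,.
\]
In any other round do nothing. Let $R_\ell$ be the value of $R$ after round $\ell$.

\item \emph{Peeling weights.} Do the following for every $R\in\{R_0,\dots,R_{M-1}\}$ and every $T\subseteq Z'$ of size $5t$. Start with $w=\one_{N(T)}\in\R^X$. As long as $\|R\diag(w)^{1/2}\|>2\alpha\kappa$, take a top left singular vector $\psi$ of this matrix, set $\tau_x=(R^\top\psi)_x^2$ and $\tau_{\max}=\max\{\tau_x:w_x>0\}$, and update
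\[
w_x\leftarrow(1-\tau_x/\tau_{\max})\,w_x\qquad(x\in X)\,.
\]
At the end, let $z=\one_{N(T)}-w$ be the weight that was removed, and record the set
\[
W=\{y\in Y:(Rz)_y\le-\delta\kappa\}\,.
\]

\item \emph{Peeling vertices.} For every recorded $W$, let $U$ be the set of $v\in V$ that have at most $\delta\kappa$ non-neighbors in $W$ in the input graph $G$. Repeatedly delete from $U$ a vertex of least degree in $G[U]$, until $U$ is a clique. If it has size $k$, add it to the list.
\end{enumerate}

\subsection{Deterministic properties}
Each of the three peeling processes comes with a guarantee. The first says that the descent in Step (2) is short, and that it can only harm vectors which are correlated with the directions it removes.

\begin{Lemma}\label{lem:directions}
Step (2) makes at most $L$ moves. If $\varphi_1,\varphi_2,\dots$ are the directions of these moves, then for all $\ell\le M$ and all $s\in\R^X$,
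\[
\|R_\ell\|\le\Lambda\kappa\qquad\text{and}\qquad\|(R_\ell-R_0)s\|^2\le\Lambda^2\kappa^2\sum_j\langle\varphi_j,s\rangle^2\,.
\]
\end{Lemma}

\begin{proof}
A move lowers $\|R\|_\Fr^2$ by $\|R\varphi\|^2>\alpha^2\kappa^2$, and $\|R_0\|_\Fr^2\le b^2$. So there are at most $b^2/(\alpha\kappa)^2=L$ moves. With $P_j=\Id-\varphi_j\varphi_j^\top$, we have $R_\ell=R_0P_1\cdots P_h$ for some $h$, and $\|R_0\|\le\Lambda\kappa$. This gives the first bound. For any vector $s'$, the two terms in $s-P_js'=(\Id-P_j)s+P_j(s-s')$ are orthogonal, whence
\[
\|s-P_js'\|^2\le\langle\varphi_j,s\rangle^2+\|s-s'\|^2\,.
\]
By induction, $\|s-P_1\cdots P_hs\|^2\le\sum_{j\le h}\langle\varphi_j,s\rangle^2$, which gives the second bound.
\end{proof}

The second says that if the matrix is small outside a hidden set of columns, then the weight removed in Step (3) can stand in for the indicator of that set.

\begin{Lemma}\label{lem:weights}
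The loop in Step (3) ends after at most $b$ iterations. If $A\subseteq N(T)$ satisfies $|A|\le2\kappa$ and $\|RD_{N(T)\setminus A}\|\le\alpha\kappa$, then
\[
\|Rz-R\one_A\|\le4\alpha\kappa^{3/2}\,.
\]
\end{Lemma}

\begin{proof}
Each iteration keeps $w$ in $[0,1]^X$ and sets a positive coordinate to zero, which proves the first claim. Write $A'=N(T)\setminus A$. In an iteration, the vertex $x$ loses weight $w_x\tau_x/\tau_{\max}$, and
\[
\sum_{x\in N(T)}w_x\tau_x=\|R\diag(w)^{1/2}\|^2>4\alpha^2\kappa^2\,,\qquad\sum_{x\in A'}w_x\tau_x\le\|D_{A'}R^\top\psi\|^2\le\alpha^2\kappa^2\,.
\]
So $A'$ always loses at most a third as much weight as $A$ does. At the end, therefore,
\[
\|D_{A'}z\|^2\le\sum_{x\in A'}z_x\le\frac13\sum_{x\in A}z_x\le\frac{2\kappa}3\,.
\]
Now $z-\one_A=D_{A'}z-D_Aw$, and $D_Aw=\diag(w)^{1/2}D_A\sqrt w$, where the square root is entrywise and $\|D_A\sqrt w\|^2\le|A|$. By the hypothesis and the stopping rule,
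\[
\|R(z-\one_A)\|\le\alpha\kappa\sqrt{2\kappa/3}+2\alpha\kappa\sqrt{2\kappa}\le4\alpha\kappa^{3/2}\,.\qedhere
\]
\end{proof}

Lemmas~\ref{lem:directions} and~\ref{lem:weights} show that the algorithm runs in time $n^{O(t)}$ on every input. The last process is the one studied in~\cite{FR10,GJX23}, and we need it only close to $S$. Let $\mathcal E$ be the event that every $v\notin S$ has more than $pk/2$ non-neighbors in $S$.

\begin{Lemma}\label{lem:vertices}
For $n$ large, $\P(\mathcal E^c)\le ne^{-pk/12}$. On $\mathcal E$, if $S\subseteq U$ and $|U\setminus S|\le pk/4$, then repeatedly deleting a vertex of least degree from $U$ until a clique remains yields $S$.
\end{Lemma}

\begin{proof}
Given $v\notin S$, the number of non-neighbors of $v$ in $S$ is hypergeometric with mean at least $k(pn-1)/(n-1)\ge0.9pk$. The first claim follows from the Chernoff bound with $\theta=4/9$ and a union bound. For the second, a vertex of $S$ has at most $pk/4$ non-neighbors in $U$, while a vertex of $U\setminus S$ has more than $pk/2$. So as long as $U\ne S$, it is not a clique, and the deleted vertex lies outside $S$.
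\end{proof}

\section{Recovery from the full-space initialization}\label{sec:recovery}

In this section we prove Theorem~\ref{thm:main}. We analyze the trials in the \emph{Bernoulli model}, in which $S$ contains each vertex independently with probability $q$, and return to sets of fixed size at the end. The parameters $k$ and $q$ given to the algorithm stay fixed.

Consider one trial, and condition on everything that happened in the earlier ones. Let $S_0$ be the intersection of $S$ with the $4b$ vertices of the trial. Then $S_0,S_1,\dots,S_{m-1}$ are independent and identically distributed, and $G^+$ is obtained from the host by completing all $m$ of them to cliques. Here and in Section~\ref{sec:deferred}, $o(1)$ denotes a quantity that tends to zero as $q\to0$ with $p$ fixed, uniformly in $n$, the host, and the earlier trials.

Let $d_y=\sum_{x\in X}B_{yx}$, and define $u\in\R^Y$ by
\[
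u_y=q\,d_y\,\one\{y\in S\}\,.
\]
This is roughly the number of missing edges between $y$ and $X$ that the planting of $S$ filled in. Let $V_{\rm bad}$ be the set of $v\in V$ that have at most $2\delta\kappa$ non-neighbors in $S\cap Y$ in the host $H$. We first record some typical properties of the trial.

\begin{Lemma}\label{lem:typical}
Each round is admissible with probability at least $0.99-o(1)$. With probability $1-o(1)$, all of the following hold:
\[
|S\cap X|\le2\kappa\,,\qquad|S\cap Z'|\ge5t\,,\qquad\min_{y\in Y}d_y\ge2\delta b\,,\qquad|V_{\rm bad}|\le pk/4\,.
\]
\end{Lemma}

The proof of the theorem rests on two facts about Step (2): it preserves the signal of the clique, and it removes the structure of the host from the neighborhood of a tuple inside the clique. To state them, let $T^*$ consist of the first $5t$ entries of $Z'$ that lie in $S$, if there are that many.

\begin{Lemma}[The clique survives]\label{lem:survive}
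With probability at least $0.97-o(1)$,
\[
\max_{0\le\ell\le M}\|R_\ell\one_{S\cap X}+u\|\le4\alpha\kappa^{3/2}\,.
\]
\end{Lemma}

\begin{Lemma}[The host is removed]\label{lem:removed}
With probability at least $0.98-o(1)$, the tuple $T^*$ exists and there is an $\ell\in\{0,\dots,M-1\}$ such that
\[
\|R_\ell D_{N(T^*)\setminus S}\|\le\alpha\kappa\,.
\]
\end{Lemma}

The three lemmas are proved in Section~\ref{sec:deferred}. Call the trial \emph{successful} if $|V_{\rm bad}|\le pk/4$ and some recorded set $W$ satisfies $|W\triangle(S\cap Y)|\le\delta\kappa$.

\begin{Prop}\label{prop:trial}
If $q_0$ is small enough, then in the Bernoulli model each trial is successful with probability at least $0.9$, conditionally on the earlier trials.
\end{Prop}

\begin{proof}
The events of Lemmas~\ref{lem:typical}--\ref{lem:removed} hold together with probability at least $0.95-o(1)$. Suppose that they hold, and consider Step (3) with $T=T^*$ and $R=R_\ell$, where $\ell$ is given by Lemma~\ref{lem:removed}. Since $T^*\subseteq S$, we have $S\cap X\subseteq N(T^*)$. Lemma~\ref{lem:weights} with $A=S\cap X$, together with Lemma~\ref{lem:survive}, gives
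\[
\|Rz+u\|\le8\alpha\kappa^{3/2}=(\delta\kappa)^{3/2}\,.
\]
We have $u_y\ge2\delta\kappa$ for $y\in S\cap Y$ and $u_y=0$ otherwise. Hence every $y\in W\triangle(S\cap Y)$ satisfies $|(Rz+u)_y|\ge\delta\kappa$, and there are at most $(\delta\kappa)^3/(\delta\kappa)^2=\delta\kappa$ such vertices.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
We now work with $G\sim\G(H,k)$. Let $\sigma=k^2/(C^2n)\ge1$. Since $\sigma\le k/C^2\le pk/128$ and $k\ge\sqrt n$, Lemma~\ref{lem:vertices} gives $\P(\mathcal E^c)\le\frac12e^{-\sigma}$ for $n$ large.

Suppose first that $q\le q_0$. We claim that on $\mathcal E$, a successful trial puts $S$ on the list. Take $W$ with $|W\triangle(S\cap Y)|\le\delta\kappa$. The non-neighbors in $W$ of a vertex of $S$ all lie in $W\setminus S$, so there are at most $\delta\kappa$ of them. A vertex outside $S\cup V_{\rm bad}$ has the same neighbors in $G$ as in $H$. It therefore has more than $2\delta\kappa$ non-neighbors in $S\cap Y$, and more than $\delta\kappa$ in $W$. Thus the set $U$ in Step (4) satisfies $S\subseteq U\subseteq S\cup V_{\rm bad}$, and the claim follows from Lemma~\ref{lem:vertices}.

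By Proposition~\ref{prop:trial}, in the Bernoulli model all trials fail with probability at most $10^{-J}$. To transfer this bound, fix the random choices of the algorithm. They determine the set $\Omega$ of vertices used in the trials, and $|\Omega|\le n/2$. Whether all trials fail is then determined by $S\cap\Omega$. A uniform $k$-set is a Bernoulli set conditioned to have size $k$. For $A\subseteq\Omega$, this conditioning multiplies the probability of $\{S\cap\Omega=A\}$ by
\[
\frac{\P(\Bin(n-|\Omega|,q)=k-|A|)}{\P(\Bin(n,q)=k)}\le\frac{(k(1-q)/2)^{-1/2}}{(8k(1-q))^{-1/2}}=4\,.
\]
Here we used Stirling's formula in the denominator, and in the numerator the standard fact that no atom of a binomial law exceeds the reciprocal of its standard deviation. Finally, $pn/(16b)\ge pk^2/(32\lambda n)=4\sigma$ by~\eqref{eq:constants} and~\eqref{eq:relations}, so $J\ge3\sigma$. The list therefore misses $S$ with probability at most $4\cdot10^{-3\sigma}+\frac12e^{-\sigma}\le e^{-\sigma}$.

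Suppose next that $q>q_0$, and let $t_0=\lceil\frac2p\log\frac4{pq_0}\rceil$. In this case the algorithm does not use trials. For every $T\in V^{t_0}$, it applies the vertex peeling of Step (4) to the set $U_T$ of vertices with no non-neighbor in $T$. If $T\in S^{t_0}$, then $S\subseteq U_T$. On $\mathcal E$, the average of $|U_T\setminus S|$ over $T\in S^{t_0}$ is at most $n(1-p/2)^{t_0}\le pk/4$. So by Lemma~\ref{lem:vertices}, some $T$ yields $S$.

For the last assertion, suppose that $\mathcal E$ holds and that $K\ne S$ is a $k$-clique of $G$. Then $K$ contains a vertex outside $S$, so it misses more than $pk/2$ vertices of $S$. Hence $K\setminus S$ is a clique of $H$ of size greater than $pk/2$.
\end{proof}

\section{Deferred proofs}\label{sec:deferred}

We keep the setting of Section~\ref{sec:recovery}: a single trial in the Bernoulli model. Think of each of the $4b$ positions in $X,Y,Z,Z'$ as carrying a vertex and $m$ \emph{marks}, which say whether that vertex lies in $S_0,\dots,S_{m-1}$. All marks are independent $\mathrm{Bernoulli}(q)$ variables, and they are independent of the vertices.

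\subsection{Typical properties of a trial}

\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem:typical}}}]
Every vertex has at least $pn-1$ non-neighbors in $H$, and the trials use at most $pn/4$ vertices in all. So if we reveal the positions one at a time, in any order, each new vertex is a non-neighbor in $H$ of a given $v\in V$ with conditional probability at least $p/2$.

Fix a position and reveal its vertex $v$ and its marks. The number of cliques $S_i$ containing $v$ is binomial with mean at most $1/(8q)$, so it is at most $1/(2q)$ except with probability $e^{-1/(12q)}$. On that event, each position revealed later holds a non-neighbor of $v$ in $G^+$ with conditional probability at least
\[
\frac p2(1-q)^{1/(2q)}\ge\frac p4\,.
\]
Applied to a position in $X$ and the $t$ positions of $T_{\ell,g}$, this gives
\[
\E|N(T_{\ell,g})|\le b\big[(1-p/4)^t+e^{-1/(12q)}\big]\le\big(\tfrac1{500}+o(1)\big)\rho b\,.
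\]
Markov's inequality and a union bound over the five groups prove the claim about admissibility. Applied to a position in $Y$, it shows that on the event above $d_y$ dominates $\Bin(b,p/4)$. As $2\delta b=pb/8$ and $b=\Theta(q^{-2})$,
\[
\P\big(\min_yd_y<2\delta b\big)\le b\big(e^{-1/(12q)}+e^{-pb/32}\big)=o(1)\,.
\]

For each $v\in V$, the number of its non-neighbors in $H$ that lie in $S\cap Y$ dominates $\Bin(b,pq/2)$, which has mean $p\kappa/2=8\delta\kappa$. Hence $\P(v\in V_{\rm bad})\le e^{-p\kappa/16}\le e^{-p/(16q)}$, and by Markov's inequality,
\[
\P(|V_{\rm bad}|>pk/4)\le\frac4{pq}e^{-p/(16q)}=o(1)\,.
\]
The other two claims hold because $|S\cap X|$ and $|S\cap Z'|$ are binomial with mean $\kappa\ge1/q$.
\end{proof}

\subsection{Survival of the clique}
For $0\le i<m$, define the centered indicators
\[
s_i=\one_{S_i\cap X}-q\one_X\in\R^X\,,\qquad s_i'=\one_{S_i\cap Y}-q\one_Y\in\R^Y\,.
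\]
Let $\Xi$ and $\Xi'$ be the $b\times m$ matrices with columns $s_i$ and $s_i'$, respectively. The next estimate is uniform over all directions available to the descent, so it applies however these depend on the cliques.

\begin{Lemma}\label{lem:uniform}
Let $\mathcal G$ be the event that $\|\Xi'\|^2\le2c_*\kappa$ and that, for every admissible round $\ell$ and every unit vector $\varphi$ supported on $N(T_\ell)$,
\begin{equation}\label{eq:uniform}
\sum_{i=0}^{m-1}\langle\varphi,s_i\rangle^2\le10\,c_*\rho\kappa\,.
\end{equation}
Then $\P(\mathcal G)=1-o(1)$.
\end{Lemma}

\begin{proof}
The bound on $\Xi'$ is Lemma~\ref{lem:bvh} with $r=2b$. For~\eqref{eq:uniform}, we must deal with the fact that $N(T_\ell)$ depends on the cliques. This is the purpose of the five groups.

Let $I_{\ell,g}=\{i:S_i\cap T_{\ell,g}=\emptyset\}$, and let $\Xi_{\ell,g}$ be the submatrix of $\Xi$ with rows $N(T_{\ell,g})$ and columns $I_{\ell,g}$. Condition on all the vertices, on the marks of $T_{\ell,g}$, and on the sets $S_i\cap X$ with $i\notin I_{\ell,g}$. This determines $I_{\ell,g}$ and $N(T_{\ell,g})$, because a clique that misses $T_{\ell,g}$ adds no edge at a vertex of $T_{\ell,g}$. It leaves the entries of $\Xi_{\ell,g}$ independent with law $\mathrm{Bernoulli}(q)-q$. Recall that $m\le\rho b$. By Lemma~\ref{lem:bvh} with $r=2\rho b$, and a union bound over the at most $b$ pairs $(\ell,g)$, we have
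\begin{equation}\label{eq:submatrix}
\|\Xi_{\ell,g}\|^2\le2c_*\rho\kappa\qquad\text{for all $(\ell,g)$ with }|N(T_{\ell,g})|\le\rho b\,,
\end{equation}
except with probability $2\rho b^2e^{-2\rho\kappa/c_*}=o(1)$.

The probability that some $S_i$ meets all five groups of some $T_\ell$ is at most $Mm(tq)^5=O(q)$. Outside this event, for every $\ell$, the sets $I_{\ell,1},\dots,I_{\ell,5}$ cover $\{0,\dots,m-1\}$. A unit vector $\varphi$ supported on $N(T_\ell)$ is supported on each $N(T_{\ell,g})$, so
\[
\sum_{i=0}^{m-1}\langle\varphi,s_i\rangle^2\le\sum_{g=1}^5\sum_{i\in I_{\ell,g}}\langle\varphi,s_i\rangle^2\le\sum_{g=1}^5\|\Xi_{\ell,g}\|^2\,.
\]
For an admissible round, \eqref{eq:submatrix} now gives~\eqref{eq:uniform}.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem:survive}}}]
Let $\Delta=\diag((qd_y)_{y\in Y})$, so that $\|\Delta\|\le\kappa$ and $u=\Delta s_0'+q\Delta\one_Y$. Define $\zeta=Bs_0+u$. Using $\one_{S\cap X}=s_0+q\one_X$ and $R_0s_0=(\Id-\Pi)(\zeta-u)$, we obtain
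\begin{equation}\label{eq:decomposition}
R_\ell\one_{S\cap X}+u=(\Id-\Pi)\zeta+\Pi\Delta s_0'+(R_\ell-R_0)s_0+q\big(R_\ell\one_X+\Pi\Delta\one_Y\big)\,.
\end{equation}
We bound each of the four terms by $\alpha\kappa^{3/2}$, simultaneously for all $\ell$.

By Lemma~\ref{lem:directions} and~\eqref{eq:relations}, the last term has norm at most $q\sqrt b\,(\Lambda+1)\kappa\le\sqrt{2\lambda}(\Lambda+1)\kappa$. This is at most $\alpha\kappa^{3/2}$ for $q$ small, since $\kappa\ge1/q$.

For the first term, if $y\in S$, then row $y$ of $B$ vanishes on $S\cap X$. Hence $(Bs_0)_y=-qd_y$ and $\zeta_y=0$. If $y\notin S$, then row $y$ of $B$ does not depend on $S\cap X$, and $\zeta_y=\sum_xB_{yx}(\one\{x\in S\}-q)$ has conditional second moment at most $qb=\kappa$. Since $\kappa^2\ge\lambda b$,
\begin{equation}\label{eq:term1}
\E\|\zeta\|^2\le b\kappa\le\frac{\kappa^3}\lambda\le\frac{\alpha^2\kappa^3}{100}\,.
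\end{equation}

For the two middle terms we use symmetry. Permuting $S_0,\dots,S_{m-1}$ preserves their joint law. It leaves $G^+$ unchanged, and with it $\Pi$, $\Delta$, and all the $R_\ell$. It also leaves the event $\mathcal G$ unchanged. Therefore
\begin{align}
\E\big[\one_{\mathcal G}\|\Pi\Delta s_0'\|^2\big]&=\E\Big[\one_{\mathcal G}\,\frac1m\sum_i\|\Pi\Delta s_i'\|^2\Big]\,,\label{eq:sym1}\\
\E\big[\one_{\mathcal G}\max_\ell\|(R_\ell-R_0)s_0\|^2\big]&=\E\Big[\one_{\mathcal G}\,\frac1m\sum_i\max_\ell\|(R_\ell-R_0)s_i\|^2\Big]\,.\label{eq:sym2}
\end{align}
On $\mathcal G$, both averages can be bounded deterministically. Since $\|B\|_\Fr^2\le b^2$, we have $\rank\Pi\le b^2/(\Lambda\kappa)^2\le16m/\Lambda^2$. Thus
\begin{equation}\label{eq:term2}
\frac1m\sum_i\|\Pi\Delta s_i'\|^2=\frac{\|\Pi\Delta\Xi'\|_\Fr^2}m\le\frac{\rank\Pi}m\,\|\Delta\|^2\|\Xi'\|^2\le\frac{32c_*}{\Lambda^2}\kappa^3=\frac{\alpha^2\kappa^3}{100}\,.
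\end{equation}
Every direction $\varphi_j$ removed in Step (2) satisfies~\eqref{eq:uniform}, and there are at most $L\le16m/\alpha^2$ of them. By Lemma~\ref{lem:directions},
\begin{equation}\label{eq:term3}
\frac1m\sum_i\max_\ell\|(R_\ell-R_0)s_i\|^2\le\frac{\Lambda^2\kappa^2}m\sum_j\sum_i\langle\varphi_j,s_i\rangle^2\le\frac{160\,c_*\Lambda^2\rho}{\alpha^2}\kappa^3=\frac{\alpha^2\kappa^3}{100}\,.
\end{equation}
By~\eqref{eq:term1}--\eqref{eq:term3} and Markov's inequality, for each of the first three terms of~\eqref{eq:decomposition}, the probability that $\mathcal G$ holds and that term exceeds $\alpha\kappa^{3/2}$ in norm for some $\ell$ is at most $0.01$. Lemma~\ref{lem:uniform} completes the proof.
\end{proof}

\subsection{Removal of the host}

\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem:removed}}}]
We couple $G^+$ with the graph $G^-$ in which $S$ is not planted. That is, $G^-$ is obtained from the host, on the same $4b$ vertices, by completing only $S_1,\dots,S_{m-1}$. Let $N^-(T)$ be the common neighborhood of $T$ in $X$ in the graph $G^-$. The two graphs differ only inside $S$, so for every $T$,
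\begin{equation}\label{eq:sandwich}
N(T)\setminus S\subseteq N^-(T)\subseteq N(T)\,.
\end{equation}

Fix $0\le\ell<M$, and let $\mathcal F_\ell$ be generated by the vertices and marks in $X$, $Y$, and $T_1,\dots,T_\ell$. The matrix $R_\ell$ is $\mathcal F_\ell$-measurable. Given $\mathcal F_\ell$, the set $N^-(T)$ is a function of the vertices of $T$ and of their marks for $S_1,\dots,S_{m-1}$. Whether $T^*$ exists, and which positions it occupies, is determined by the marks for $S_0$ in $Z'$. Those marks are independent of $\mathcal F_\ell$, of all vertices, and of all other marks. Consequently, given $\mathcal F_\ell$ and the existence of $T^*$, the tuple $T^*$ consists of $5t$ uniformly random distinct vertices among those not yet revealed, with independent marks for $S_1,\dots,S_{m-1}$. This is also the conditional law of $T_{\ell+1}$ given $\mathcal F_\ell$.

Since $\|RD_A\|$ is increasing in $A$, it follows from this and~\eqref{eq:sandwich} that
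\begin{align*}
\P\big(\|R_\ell D_{N(T^*)\setminus S}\|>\alpha\kappa\ \big|\ T^*\text{ exists}\big)
&\le\P\big(\|R_\ell D_{N^-(T^*)}\|>\alpha\kappa\ \big|\ T^*\text{ exists}\big)\\
&=\P\big(\|R_\ell D_{N^-(T_{\ell+1})}\|>\alpha\kappa\big)\\
&\le\P\big(\|R_\ell D_{N(T_{\ell+1})}\|>\alpha\kappa\big)\,.
\end{align*}
On the last event, round $\ell+1$ either is not admissible or makes a move. The first has probability at most $0.01+o(1)$ by Lemma~\ref{lem:typical}. By Lemma~\ref{lem:directions}, at most $L\le M/100$ rounds make a move, so for some $\ell$ the second has probability at most $0.01$. As $T^*$ exists with probability $1-o(1)$, this value of $\ell$ proves the lemma.
\end{proof}

\section{Extension to hosts of bounded density}\label{sec:density}

To prove Theorem~\ref{thm:density}, we pass to a large induced subgraph that satisfies a degree bound. This subgraph must be chosen almost independently of $S$, so that the clique remains uniformly placed inside it. We achieve this by reading it off from a sample of logarithmic size. In this section, $o(1)$ refers to $n\to\infty$.

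\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:density}}}]
If $k\ge2n/3$, take a maximal matching in the complement of $G$. Each matched pair contains a vertex outside $S$, so the unmatched vertices form a clique of size at least $2k-n\ge k/2$. From now on, assume that $k<2n/3$. Let $C$ be the constant of Theorem~\ref{thm:main} for the parameter $p/200$, and set $C'=2C/\sqrt p$.

The algorithm draws independent uniform vertices $v_1,\dots,v_f$, where $f=\lceil1000p^{-1}\log n\rceil$. Let $F$ be the set of these vertices. For every $I\subseteq[f]$, it forms
\[
V_I=\big\{v\in V\setminus F:\ v_i\text{ is a non-neighbor of $v$ in $G$ for at least $pf/64$ indices }i\in I\big\}\,.
\]
It runs the algorithm of Theorem~\ref{thm:main}, with parameter $p/200$, on each $G[V_I]$ and with every clique size between $C\sqrt{|V_I|}$ and $|V_I|$. It returns the largest clique found. Since $2^f=n^{O(1/p)}$, this takes polynomial time.

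For the analysis, start from $V$ and repeatedly delete a vertex that has fewer than $pn/8$ non-neighbors in $H$ among the remaining vertices. Let $V^\circ$ be the set that is left. At most $pn^2/8$ missing edges are lost, so at least $p\binom n2-pn^2/8\ge pn^2/4$ remain. Hence $|V^\circ|\ge\sqrt{p/2}\,n$, and every vertex of $V^\circ$ has at least $pn/8$ non-neighbors in $V^\circ$ in the host.

Let $I^*=\{i:v_i\in V^\circ\setminus S\}$ and $V^*=V_{I^*}$. The vertices $v_i$ with $i\in I^*$ have the same neighbors in $G$ as in $H$, so $V^*$ is determined by the sample and by $S\cap F$. Given $S$, the number of $i\in I^*$ for which $v_i$ is a non-neighbor of $v$ has law $\Bin(f,a_v/n)$, where $a_v$ is the number of non-neighbors of $v$ in $V^\circ\setminus S$. Since $k<2n/3$, with probability $1-o(1)$ every $v\in V^\circ$ has $a_v\ge pn/32$. The Chernoff bounds and a union bound then show that, with probability $1-o(1)$:
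\begin{itemize}
\item $V^*\supseteq V^\circ\setminus F$;
\item no vertex with fewer than $pn/128$ non-neighbors in $V^\circ$ in the host belongs to $V^*$.
\end{itemize}
Indeed, the failure probabilities for a single vertex are at most $e^{-pf/256}$ and $e^{-pf/384}$, and both are below $n^{-2}$. When these two statements hold, every vertex of $H[V^*]$ has at least $pn/128-f\ge pn/200$ non-neighbors in $V^*$. So $H[V^*]$ has maximum degree at most $(1-p/200)|V^*|$.

Now condition on a sample and a value of $S\cap F$ for which the two statements hold. Then $S\setminus F$ is a uniform subset of $V\setminus F$ of a fixed size, which is at least $k-f$. Thus $k^*=|S\cap V^*|$ is hypergeometric with mean at least $(1-o(1))\sqrt{p/2}\,k$, and $k^*\ge\sqrt p\,k/2\ge C\sqrt n$ with probability $1-o(1)$. Given $k^*$, the graph $G[V^*]$ has law $\G(H[V^*],k^*)$. By Theorem~\ref{thm:main}, the algorithm finds a clique of size $k^*$ except with probability
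\[
\exp\Big(-\frac{(k^*)^2}{C^2|V^*|}\Big)\le\exp\Big(-\frac{k^2}{C'^2n}\Big)\,.\qedhere
\]
\end{proof}

\end{document}
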